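\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Polynomial growth of periodic orbits and generalized diagonals for all polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We prove that the number $P_n$ of generalized diagonals with at most $n$ reflections grows at most polynomially in every polygon. For every triangle $P_n\le Cn^{78/11}$, and for every polygon with $k$ sides $P_n\le Cn^{3+2\sqrt{3(k-1)}}$. The same bounds hold for families of periodic orbits. The best earlier bounds were $Ce^{n^{\epsilon}}$ for almost every triangle and Katok's non-effective sub-exponential estimate for an arbitrary polygon. The proof rests on an inequality for saddle connections of translation surfaces whose constant does not depend on the genus.
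\end{abstract}

\section{Introduction}

The complexity of a polygonal billiard can be measured by counting generalized diagonals, families of periodic orbits, or the sequences of sides that orbits visit. The first count controls the other two, and we concentrate on it.

A \textsl{generalized diagonal} of a polygon $M$ is a billiard orbit which starts and ends at vertices and meets no vertex in between. We write $P_n$ for the number of generalized diagonals with at most $n$ reflections, not counting the sides of $M$. Polygons need not be convex or simply connected.

Two classical results are due to Katok \cite{K87} and Masur \cite{M88,M90}.

\begin{thm}[Katok] In every polygon $\frac1n\ln P_n\to0$.
\end{thm}

\begin{thm}[Masur] If all angles between the sides lie in $\pi\mathbb{Q}$, then $P_n$ lies between two positive multiples of $n^2$ for large $n$.
\end{thm}

Katok's proof uses the variational principle and gives no rate. He asked for an effective estimate valid in all polygons, and conjectured much more \cite{K5}.

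\begin{conj}[Katok] For every polygon and every $\epsilon>0$, $P_n=O(n^{2+\epsilon})$.
\end{conj}

The first explicit estimate for irrational polygons was Scheglov's bound $Ce^{n^{\sqrt3-1+\epsilon}}$ for almost every triangle \cite{S1}. He later strengthened it \cite{S2}.

\begin{thm}[Scheglov] For almost every triangle and every $\epsilon>0$ there is $C$ such that $P_n<Ce^{n^{\epsilon}}$.
\end{thm}

As far as we know, this is the best previous upper bound for typical triangles, and no explicit sub-exponential bound was available for arbitrary polygons (see \cite{FT,KNT}). Polynomial bounds were known for weaker questions: for orbits with a fixed initial direction \cite{GT}, for orbits joining a given point to almost every other point \cite{GR}, and along a subsequence of times in a Baire generic polygon \cite{KNT}.

Define the \textsl{rank} $d$ of a polygon as the dimension over $\mathbb{Q}$ of the subspace of $\mathbb{R}/\pi\mathbb{Q}$ spanned by the angles between its sides. Rational polygons have rank $0$, and a polygon with $k$ sides has rank at most $k-1$. Our main result is the following.

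\begin{thm}[Polynomial estimate]\label{main}
For every polygon of rank $d\ge1$ there is $C>0$ such that for all $n\ge1$
\[
P_n\le Cn^{\kappa(d)},\qquad \kappa(d)=\min\Big\{\frac{60+9d}{11},\ 3+2\sqrt{3d}\Big\}.
\]
For every triangle with smallest angle $\delta$ we have $P_n\le C_0\,\delta^{-60/11}n^{78/11}$, where $C_0$ is an absolute constant.
\end{thm}

The theorem has no exceptional set and no Diophantine condition. It does not reach the exponent $2+\epsilon$, and Conjecture 1 remains open.

We deduce Theorem \ref{main} from an estimate for translation surfaces. Call a pair $(s,\sigma)$ \textsl{admissible} if
\[
s\ge1\ \text{ and }\ \sigma=s+3,\qquad\text{or}\qquad (s,\sigma)=(3,60/11).
\]

\begin{thm}[Saddle connections in arbitrary genus]\label{sc}
Let $(s,\sigma)$ be admissible. There is a constant $C(s,\sigma)$ such that for every closed translation surface and any of its Delaunay triangulations
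\[
\sum_{\text{saddle connections }\gamma}|\gamma|^{-\sigma}\ \le\ C(s,\sigma)\Big(\sum_{\text{Delaunay edges }\gamma}|\gamma|^{-s}\Big)^{\sigma/s}.
\]
\end{thm}

On a fixed surface Masur's quadratic bound is stronger; see also Vorobets \cite{V} and Eskin and Masur \cite{EM}. What matters here is the dependence on the surface. Orbits with $n$ reflections can be unfolded onto a closed surface made of about $n^d$ copies of the polygon, and Theorem \ref{sc} loses only a power of this number.

To prove Theorem \ref{sc} we deform the surface by $SL_2(\mathbb{R})$ and add up an explicit weight over its Delaunay triangles. This gives a function on the hyperbolic plane which stays $C^1$ when the triangulation changes. A power $u$ of this function satisfies $\Delta u\le\lambda u$, with $\lambda$ independent of the surface. Each saddle connection forces a peak of $u$ on large circles, and the differential inequality limits the total mass of these peaks.

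Several ingredients are borrowed. Counting saddle connections through circle averages of a function which detects short ones is the method of \cite{EM}. Delaunay triangulations of flat surfaces go back to \cite{MS}, and their variation over the hyperbolic plane was studied by Veech and Bowman \cite{Bo}. The cancellation in the gradient of our weight is analogous to the one in Rivin's volume functional \cite{R} and in Csik\'os's formula for a union of balls \cite{Cs}. The unfolding is that of \cite{KZ}, and the polynomial growth of its group was already used in \cite{GT}.

\section{Triangle weights}

In Sections 2 and 3 we fix an admissible pair $(s,\sigma)$. The letters $c,C$ in these sections denote positive constants depending only on this pair.

\subsection{The plane of metrics}

For $z=x+\mathrm{i}y$ in the upper half-plane $\HH$ and $v=(a,b)\in\mathbb{R}^2$ put
\[
|v|_z=|a+bz|/\sqrt y .
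\]
These are all the Euclidean norms on $\mathbb{R}^2$ with the standard area, and $z=\mathrm{i}$ gives the standard norm. A linear change of coordinates with determinant $\pm1$ acts on $\HH$ as a hyperbolic isometry.

Gradients, their inner products and the Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$ refer to the hyperbolic metric. We write
\[
\lambda_s=\frac{s(s-2)}4,\qquad \nu_v=-2\nabla\ln|v|_z\quad(v\neq0).
\]

\begin{Lemma}\label{vec}
For every real $r$ we have $\Delta|v|_z^{-r}=\lambda_r|v|_z^{-r}$. Moreover $\langle\nu_v,\nu_w\rangle=\cos2\beta$, where $\beta$ is the angle between $v$ and $w$ in the metric $z$. In particular $\|\nu_v\|=1$.
\end{Lemma}

\begin{proof}
After a linear change and a rescaling, $v=(1,0)$. Then $|v|_z^{-r}=y^{r/2}$ and $\nu_v=\nabla\ln y$. This gives the first claim, and the second one when $w$ is parallel to $v$. Otherwise we may also take $w=(0,1)$. Then $\beta=\arg z$ and $\nu_w=\nabla\ln y-2\nabla\ln|z|$, so $\langle\nu_v,\nu_w\rangle=1-2y^2/|z|^2=\cos2\beta$.
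\end{proof}

\subsection{The weight of a triangle}

For $0<\alpha<\pi$ let
\[
J(\alpha)=\int_\alpha^{\pi/2}\sin^s\tau\,d\tau .
\]
This function is decreasing, and $J(\pi-\alpha)=-J(\alpha)$.

Let $T\subset\mathbb{R}^2$ be a triangle with side vectors $v_1,v_2,v_3$, and put $\nu_i=\nu_{v_i}$. In the metric $z$, let $\ell_i$ be the side lengths, $\alpha_i$ the opposite angles, and $D=\ell_i/\sin\alpha_i$ the diameter of the circumscribed circle.

\medskip
\noindent\textbf{Definition.} The \textsl{weight} of $T$ is the smooth function on $\HH$ given by
\[
F_T=w_1+w_2+w_3,\qquad w_i=\ell_i^{-s}J(\alpha_i).
\]
We also put $S_T=D^{-s}\sin\alpha_1\sin\alpha_2\sin\alpha_3$.

\begin{Lemma}\label{size}
$c\sum_i\ell_i^{-s}\le F_T\le C\sum_i\ell_i^{-s}$.
\end{Lemma}

\begin{proof}
The upper bound follows from $|J|\le\pi/2$. For the lower bound let $\alpha_1\le\alpha_2\le\alpha_3$. Since $\alpha_2\le\min(\alpha_3,\pi-\alpha_3)$, we have $J(\alpha_2)\ge|J(\alpha_3)|$. Also $\ell_2\le\ell_3$, so $w_2+w_3\ge0$. Hence $F_T\ge w_1\ge J(\pi/3)\ell_1^{-s}$, and $\ell_1$ is the shortest side.
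\end{proof}

\begin{Lemma}\label{der}
$\nabla F_T=\frac s2\sum_iw_i\nu_i$ and $\Delta F_T=\lambda_sF_T+2sS_T$.
\end{Lemma}

\begin{proof}
The number $\ell_i^{-s}J'(\alpha_i)=-D^{-s}$ does not depend on $i$, and $\sum\nabla\alpha_i=0$. So the terms of $\nabla F_T$ that come from differentiating the angles cancel. The remaining terms give the first formula.

To compute $\Delta w_1$, we make a linear change and a rescaling so that $T$ has vertices $(0,0),(1,0),(0,1)$ and $v_1=(1,0)$. In the metric $z$ the triangle is similar to the one with vertices $0,1,z$ in $\mathbb{C}$. Thus
\[
\ell_1^{-s}=y^{s/2},\qquad \alpha_2=\arg z,\qquad \alpha_3=\pi-\arg(z-1),\qquad \alpha_1=\arg\frac{z-1}{z}.
\]
Put $b_i=\sin\alpha_i\cos\alpha_i$. The function $\alpha_1$ is harmonic, and
\[
\|\nabla\alpha_1\|=\frac{y}{|z|\,|z-1|}=\sin\alpha_1,\qquad
y\,\partial_y\alpha_1=-y\,\partial_y\alpha_2-y\,\partial_y\alpha_3=-b_2-b_3 .
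\]
Therefore
\begin{align*}
\Delta w_1-\lambda_sw_1&=y^{s/2}\big(sJ'(\alpha_1)\,y\,\partial_y\alpha_1+J''(\alpha_1)\sin^2\alpha_1\big)\\
&=s\,y^{s/2}\sin^s\alpha_1\,(b_2+b_3-b_1)=sD^{-s}(b_2+b_3-b_1).
\end{align*}
The last expression does not depend on the normalization. Adding the three such identities and using $b_1+b_2+b_3=2\sin\alpha_1\sin\alpha_2\sin\alpha_3$ gives the second formula.
\end{proof}

\subsection{The main estimate for one triangle}

For $a>0$ and a tangent vector $\xi$ at a given point of $\HH$, set
\[
Q(a,\xi)=a-\|\xi\|^2/a .
\]
This function is homogeneous of degree one. By the Cauchy--Schwarz inequality it is superadditive:
\begin{equation}\label{super}
Q(a+a',\xi+\xi')\ge Q(a,\xi)+Q(a',\xi').
\end{equation}

The sides of a triangle point in different directions, so they cannot all be shortened at the maximal rate at once. The next lemma shows that the resulting defect in the gradient controls the term $S_T$ in the Laplacian.

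\begin{Lemma}\label{key}
For every triangle and every $z\in\HH$,
\[
Q\Big(F_T,\frac2s\nabla F_T\Big)\ge\frac{8}{\sigma-s}\,S_T .
\]
\end{Lemma}

\begin{proof}
Put $x_i=\cot\alpha_i$, $E=x_1+x_2+x_3$ and $\Pi=x_1x_2x_3$. For $\{i,j,l\}=\{1,2,3\}$ we have
\[
\sum_{i<j}x_ix_j=1,\qquad \sin^2\alpha_l=(x_i+x_j)\sin\alpha_1\sin\alpha_2\sin\alpha_3 .
\]
The second identity gives $E>0$. The inequality $(a+b+b')^2\ge3(ab+bb'+b'a)$, applied to the numbers $x_i$ and to the numbers $x_ix_j$, gives
\begin{equation}\label{EP}
E^2\ge3,\qquad \Pi\le\frac1{3E}.
\end{equation}

By Lemma \ref{vec}, $1-\langle\nu_i,\nu_j\rangle=2\sin^2\alpha_l$. So for real numbers $a_1,a_2,a_3$ with positive sum,
\begin{equation}\label{rho}
Q\Big(\sum a_i,\sum a_i\nu_i\Big)=4\rho(a)\prod_i\sin\alpha_i,\qquad
\rho(a)=\frac{\sum_{i<j}a_ia_j(x_i+x_j)}{a_1+a_2+a_3}.
\end{equation}
The substitution $\cos\tau=t\cos\alpha$ in the definition of $J$ shows that $w_i=D^{-s}a_i$, where
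\[
a_i=x_ih(x_i),\qquad h(x)=\int_0^1\big(1+(1-t^2)x^2\big)^{(s-1)/2}dt .
\]
By Lemma \ref{der} and \eqref{rho}, it remains to prove $\rho(a)\ge2/(\sigma-s)$ for these $a_i$.

\medskip
\noindent\textsl{The case $\sigma=s+3$.} For the triple $x=(x_1,x_2,x_3)$, \eqref{EP} gives
\[
\rho(x)=\frac{E-3\Pi}{E}\ge1-\frac1{E^2}\ge\frac23 .
\]
Order the angles increasingly, so that $x_1\ge x_2\ge|x_3|$. Since $s\ge1$, the function $h$ is at least $1$ and is a non-decreasing function of $|x|$. Hence $a_i=h(x_3)x_i+r_i$ with all $r_i\ge0$. For $r>0$ we have $Q(r,r\nu_i)=0$. So \eqref{super} and \eqref{rho} give $\rho(a)\ge h(x_3)\rho(x)\ge2/3$.

\medskip
\noindent\textsl{The case $(s,\sigma)=(3,60/11)$.} Now $h(x)=1+\frac23x^2$, and we need $\rho(a)\ge22/27$. Using $\sum_{i<j}x_ix_j=1$ we find
\begin{align*}
\sum_{i<j}x_ix_j(x_i+x_j)&=E-3\Pi,\\
\sum_{i<j}x_ix_j(x_i+x_j)(x_i^2+x_j^2)&=E^3-2E+4\Pi-3E^2\Pi,\\
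\sum_{i<j}x_i^3x_j^3(x_i+x_j)&=E-\Pi-3E^2\Pi+5E\Pi^2 .
\end{align*}
The numerator $A$ of $\rho(a)$ is the combination of these sums with coefficients $1,\frac23,\frac49$. The denominator is $B=\frac23E^3-E+2\Pi$, which is positive by Lemma \ref{size}. Thus
\[
\frac{81}5\Big(A-\frac{22}{27}B\Big)=2E^3+15E-39\Pi-54E^2\Pi+36E\Pi^2 .
\]
For $\Pi\le1/(3E)$ the right side is decreasing in $\Pi$. At $\Pi=1/(3E)$ it equals $(2E^2+3)(E^2-3)/E$, which is non-negative by \eqref{EP}.
\end{proof}

\section{Geometry of saddle connections}

A \textsl{closed translation surface} $X$ is obtained from finitely many plane triangles by gluing all their sides in pairs by translations, with paired sides having opposite outward normals. We allow $X$ to be disconnected. Let $\Sigma$ be the set of vertices, including those of total angle $2\pi$.

A \textsl{saddle connection} is an unoriented straight segment with endpoints in $\Sigma$ and no point of $\Sigma$ in its interior. Only finitely many of them have length below a given bound. All triangulations below have vertex set $\Sigma$ and saddle connections as edges. They all have the same number $V$ of triangles, since the total angle at $\Sigma$ is $\pi V$, and they have $3V/2$ edges.

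\subsection{Delaunay triangulations}

Let $X_z$ be the surface $X$ with the flat metric given by $|\cdot|_z$. An \textsl{empty disc} is a continuous map from a closed round disc to $X_z$ which is a local isometry on the interior and sends no interior point to $\Sigma$. We use the following facts from \cite[Section 2]{BS}.

\medskip
1) For each empty disc which meets $\Sigma$, take the image of the convex hull of the preimage of $\Sigma$. These images are the cells of a tessellation of $X_z$, the \textsl{Delaunay tessellation}. Its faces are thus convex polygons inscribed in circles. Its edges come from the empty discs in which exactly two points are sent to $\Sigma$.

2) A triangulation is called \textsl{Delaunay} if it is obtained by dividing these faces by diagonals. This holds if and only if, for every edge $\gamma$, the two opposite angles satisfy $\alpha_\gamma+\alpha'_\gamma\le\pi$.
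\medskip

For a triangulation $\TT$ put $\Phi_\TT=\sum_{T\in\TT}F_T$. Define
\[
\Phi(z)=\Phi_\TT(z),\qquad\text{where $\TT$ is a Delaunay triangulation of $X_z$.}
\]

\begin{Lemma}\label{reg}
The function $\Phi$ is well defined and of class $C^1$, with locally Lipschitz gradient, and $\|\nabla\Phi\|\le\frac s2\Phi$. Almost every point of $\HH$ has a neighbourhood on which $\Phi=\Phi_\TT$ for a single $\TT$.
\end{Lemma}

\begin{proof}
Collecting terms by edges and using Lemma \ref{der}, we get
\[
\Phi_\TT=\sum_\gamma W_\gamma,\qquad \nabla\Phi_\TT=\frac s2\sum_\gamma W_\gamma\nu_\gamma,\qquad
W_\gamma=|\gamma|_z^{-s}\big(J(\alpha_\gamma)+J(\alpha_\gamma')\big).
\]
Suppose that $\TT$ is Delaunay at $z$. Then every $W_\gamma$ is non-negative, so $\|\nabla\Phi_\TT\|\le\frac s2\Phi_\TT$ at $z$.

If $\gamma$ is a diagonal of a face, then $\alpha_\gamma+\alpha_\gamma'=\pi$ and $W_\gamma=0$. If $\gamma$ is an edge of the tessellation, then $\alpha_\gamma,\alpha'_\gamma$ are inscribed angles of the adjacent faces, and do not depend on how these faces are divided. Hence neither $\Phi_\TT(z)$ nor $\nabla\Phi_\TT(z)$ depends on the choice of the Delaunay triangulation.

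Let $\Omega_\TT\subset\HH$ be the set where $\TT$ is Delaunay. It is defined by the inequalities $\cot\alpha_\gamma+\cot\alpha_\gamma'\ge0$. The cotangent of an angle of a triangle is the inner product of the two adjacent sides divided by twice the area. So these inequalities are linear in the quadratic form $|\cdot|_z^2$, and $\Omega_\TT$ is closed and hyperbolically convex.

The radius of an empty disc is at most the largest distance from a point of $X_z$ to $\Sigma$. So Delaunay edges have bounded length when $z$ ranges over a compact set, and only finitely many $\Omega_\TT$ meet that set.

Thus $\HH$ has a locally finite cover by closed convex sets. On each of them $\Phi$ is the restriction of a smooth function, and these functions have equal values and gradients on the overlaps. This proves the regularity of $\Phi$. The last claim holds because the boundary of a convex set has measure zero.
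\end{proof}

\begin{Lemma}\label{supersol}
The function $u=\Phi^{\sigma/s}$ satisfies $\Delta u\le\lambda_\sigma u$ almost everywhere.
\end{Lemma}

\begin{proof}
Work on an open set where $\Phi=\Phi_\TT$, and put $q=\frac4{s^2}\|\nabla\ln\Phi\|^2$. By Lemmas \ref{der} and \ref{key} and by \eqref{super},
\begin{align*}
\Delta\Phi-\lambda_s\Phi=2s\sum_TS_T&\le\frac{s(\sigma-s)}4\sum_TQ\Big(F_T,\frac2s\nabla F_T\Big)\\
&\le\frac{s(\sigma-s)}4\,Q\Big(\Phi,\frac2s\nabla\Phi\Big)=\frac{s(\sigma-s)}4(1-q)\Phi .
\end{align*}
Consequently
\begin{align*}
\frac{\Delta u}u&=\frac\sigma s\,\frac{\Delta\Phi}\Phi+\frac\sigma s\Big(\frac\sigma s-1\Big)\frac{s^2}4\,q\\
&\le\frac{\sigma(s-2)}4+\frac{\sigma(\sigma-s)}4(1-q)+\frac{\sigma(\sigma-s)}4\,q=\lambda_\sigma .\qedhere
\end{align*}
\end{proof}

\subsection{Counting saddle connections}

\begin{proof}[Proof of Theorem \ref{sc}]
For $t\ge0$ and $\theta\in\mathbb{R}/\pi\mathbb{Z}$, let $z(t,\theta)$ be the metric which multiplies standard lengths by $e^{-t/2}$ in the direction $\theta$ and by $e^{t/2}$ in the perpendicular direction. As $\theta$ varies, $z(t,\theta)$ runs once around the circle of radius $t$ about $\mathrm{i}$, with speed $2\sinh t$. Let $\bar u(t)$ be the mean of $u$ on this circle.

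\medskip
\noindent\textsl{Upper bound for $\bar u$.} The mean of $|(1,0)|_z^{-\sigma}$ on the same circle is
\[
\varphi(t)=\frac1\pi\int_{-\pi/2}^{\pi/2}\big(e^{-t}\cos^2\theta+e^t\sin^2\theta\big)^{-\sigma/2}d\theta .
\]
For $t\ge1$ the expression in parentheses is at least $e^{-t}(1+ce^{2t}\theta^2)$. Since $\sigma>1$, it follows that $\varphi(t)\le Ce^{(\sigma/2-1)t}$.

Regard $\varphi$ as a radial function on $\HH$. It is smooth and positive, equals $1$ at $\mathrm{i}$, and satisfies $\Delta\varphi=\lambda_\sigma\varphi$ by Lemma \ref{vec}. The gradient of $u$ is locally Lipschitz, so Green's formula applies on the disc $U_t$ of radius $t$ about $\mathrm{i}$. Together with Lemma \ref{supersol} it gives
\[
2\pi\sinh t\,\big(\varphi\,\bar u'-\varphi'\,\bar u\big)=\int_{U_t}(\varphi\Delta u-u\Delta\varphi)\le0 .
\]
Hence $\bar u/\varphi$ is non-increasing, and
\begin{equation}\label{upper}
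\bar u(t)\le C\,u(\mathrm{i})\,e^{(\sigma/2-1)t}\qquad(t\ge1).
\end{equation}

\noindent\textsl{Lower bound for $\bar u$.} Let $\Gamma$ be a finite set of saddle connections. Let $\theta_1,\dots,\theta_m$ be their distinct directions, and let $\Gamma_j\subset\Gamma$ consist of those with direction $\theta_j$.

Each $\gamma\in\Gamma_j$ is the image of the midline of a thin rectangle $[0,|\gamma|]\times[-\eta,\eta]$, mapped to $X$ isometrically near each interior point, in which only the two ends of the midline are sent to $\Sigma$. In the metric $z(t,\theta_j)$ this rectangle has length $e^{-t/2}|\gamma|$ and height $2e^{t/2}\eta$. For large $t$ it contains the disc with diameter $\gamma$. By fact 1), $\gamma$ is then an edge of the Delaunay tessellation.

So for all large $t$, Lemma \ref{size} and the inequality $\sigma\ge s$ give
\[
u(z(t,\theta_j))\ge c\,e^{\sigma t/2}\Big(\sum_{\gamma\in\Gamma_j}|\gamma|^{-s}\Big)^{\sigma/s}\ge c\,e^{\sigma t/2}\sum_{\gamma\in\Gamma_j}|\gamma|^{-\sigma}.
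\]
The arc $|\theta-\theta_j|\le e^{-t}$ of the circle lies within distance $1$ of $z(t,\theta_j)$, and $\|\nabla\ln u\|\le\sigma/2$ by Lemma \ref{reg}. Thus the same bound holds on the whole arc, with a smaller $c$. For large $t$ these $m$ arcs are disjoint, and therefore
\begin{equation}\label{lower}
\bar u(t)\ge c\,e^{(\sigma/2-1)t}\sum_{\gamma\in\Gamma}|\gamma|^{-\sigma}.
\end{equation}

How large $t$ must be depends on $X$ and $\Gamma$, but the constants in \eqref{upper} and \eqref{lower} do not. Comparing the two gives $\sum_{\gamma\in\Gamma}|\gamma|^{-\sigma}\le C\,\Phi(\mathrm{i})^{\sigma/s}$. Since $\Gamma$ is arbitrary, the upper bound in Lemma \ref{size} finishes the proof.
\end{proof}

Let $N(X,L)$ be the number of saddle connections of length at most $L$. If $X$ has $V$ triangles and all its saddle connections have length at least $\ell$, then Theorem \ref{sc} gives
\begin{equation}\label{count}
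N(X,L)\le C\,V^{\sigma/s}\,(L/\ell)^{\sigma}.
\end{equation}

\subsection{A closed unfolding of the polygon}

Let $M$ be a polygon with sides numbered $1,\dots,k$. Triangulate it using only its vertices, and let $m_0$ be the number of triangles. Let $\ell_0>0$ be the least distance from a vertex of $M$ to a side not containing it.

Let $G$ be a group generated by involutions $r_1,\dots,r_k$ which acts linearly on $\mathbb{R}^2$, with $r_i$ acting as the linear part of the reflection in side $i$. The action need not be faithful. Denote by $B_n$ the set of products of at most $n$ generators, including the identity.

\begin{Lemma}\label{unfold}
For every $n\ge1$ there is a closed translation surface $Y_n$ with $2m_0|B_{2n}|$ triangles, all of whose saddle connections have length at least $\ell_0$, such that
\[
|B_n|\,P_n\le2N\big(Y_n,(n+1)\diam M\big).
\]
\end{Lemma}

\begin{proof}
For each $g\in B_{2n}$ take a copy $M_g^+$ of the polygon $gM$ and a copy $M_g^-$ of the polygon $-gM$. Glue side $i$ of $M_g^\pm$ to side $i$ of $M_{gr_i}^\pm$ if $gr_i\in B_{2n}$, and to side $i$ of $M_g^\mp$ otherwise.

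This pairs all the sides. In both cases the paired sides are parallel, have equal length and have opposite outward normals, so we can glue them by translations. We obtain a closed translation surface $Y_n$ with the stated number of triangles.

A saddle connection starts at a vertex of some copy of $M$. It cannot end before reaching a side of that copy which does not contain this vertex. So its length is at least $\ell_0$.

Now orient a generalized diagonal of $M$, and let $i_1,\dots,i_j$ be the sides at which it reflects, where $j\le n$. For $g\in B_n$, all the elements $g,\ gr_{i_1},\ \dots,\ gr_{i_1}\cdots r_{i_j}$ lie in $B_{2n}$. Hence the diagonal unfolds to an oriented saddle connection which passes successively through
\[
M^+_g,\quad M^+_{gr_{i_1}},\quad\dots,\quad M^+_{gr_{i_1}\cdots r_{i_j}}.
\]
Its length is at most $(n+1)\diam M$. Its first segment runs through the interior of $M_g^+$, and so determines both $g$ and the diagonal. Thus there are at least $|B_n|P_n$ oriented saddle connections of length at most $(n+1)\diam M$.
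\end{proof}

\section{Complexity estimate}

Applying \eqref{count} to the surface $Y_n$ of Lemma \ref{unfold} gives the following bound.

\begin{Theorem}\label{general}
For every admissible pair $(s,\sigma)$ there is a constant $C$, depending only on this pair, such that for every polygon $M$, every group $G$ as above and all $n\ge1$,
\[
P_n\le C\Big(\frac{\diam M}{\ell_0}\Big)^{\sigma}\,\frac{\big(m_0|B_{2n}|\big)^{\sigma/s}}{|B_n|}\;n^{\sigma}.
\]
\end{Theorem}

\subsection{Choice of constants}

\begin{proof}[Proof of Theorem \ref{main}]
Take for $G$ the subgroup of $O(2)$ generated by the linear parts of the reflections in the sides. Its rotations form an abelian subgroup of index two. This subgroup is generated by the rotations through twice the angles between the sides, so it has rank $d$. Therefore $|B_n|$ lies between two positive multiples of $n^d$, and Theorem \ref{general} gives
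\begin{equation}\label{exponent}
P_n=O\big(n^{\sigma+d(\sigma/s-1)}\big).
\end{equation}

For $(s,\sigma)=(3,60/11)$ the exponent is $(60+9d)/11$. For $\sigma=s+3$ it is $s+3+3d/s$. This is smallest at $s=\sqrt{3d}\ge1$, where it equals $3+2\sqrt{3d}$. The first statement follows.

For a triangle we use instead the fixed group
\[
G=\langle r_1,r_2,r_3\mid r_1^2=r_2^2=r_3^2=(r_1r_2r_3)^2=1\rangle\cong\mathbb{Z}^2\rtimes\mathbb{Z}/2 .
\]
It acts as required, because a product of three linear reflections of the plane is a reflection. Now $|B_n|$ lies between two absolute multiples of $n^2$, and $m_0=1$.

The distance $\ell_0$ is at least the altitude to the longest side. The ratio of that side to this altitude is the sum of the cotangents of the two adjacent angles, so $\diam M/\ell_0\le2/\delta$. Theorem \ref{general} with $(s,\sigma)=(3,60/11)$ gives $P_n\le C_0\delta^{-60/11}n^{78/11}$.
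\end{proof}

\noindent\textbf{Remark.} By \eqref{exponent}, Conjecture 1 would follow if the inequality of Theorem \ref{sc} held for pairs $(s,\sigma)$ arbitrarily close to $(2,2)$. We do not know whether it does. For the pairs $(1,4)$ and $(3,60/11)$, Lemma \ref{key} is an equality on the equilateral triangle, so at these values of $s$ its constant cannot be improved.

\subsection{Periodic orbits and words}

Let $Per_n$ be the number of combinatorial types of primitive periodic orbits with at most $n$ reflections. Let $p(n)$ be the number of sequences of $n$ sides visited consecutively by billiard orbits.

\begin{Theorem}[Growth of periodic orbits and words]
In every polygon of rank $d\ge1$ we have $Per_n=O(n^{\kappa(d)})$. If the polygon is convex, then also $p(n)=O(n^{\kappa(d)+1})$. In particular, in every triangle $Per_n=O(n^{78/11})$ and $p(n)=O(n^{89/11})$.
\end{Theorem}

\begin{proof}
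Take a periodic orbit, traversed twice if its period is odd. It lies in a maximal strip of parallel periodic orbits, and this strip determines its combinatorial type up to reversal. The boundary of the strip consists of sides of $M$ and of generalized diagonals with at most $2n$ reflections. Each side or diagonal borders at most two strips. Hence $Per_n\le4(P_{2n}+k)$.

For convex polygons, Cassaigne, Hubert and Troubetzkoy \cite[Theorem 1.1]{CHT} proved that $p(n)=\sum_{j=0}^{n-1}N_c(j)$. Here $N_c(j)$ counts the oriented generalized diagonals with at most $j$ segments, with each vertex counted as a diagonal of length zero. Hence $p(n)\le n(2P_n+k)$.

All the claims now follow from Theorem \ref{main}.
\end{proof}

\end{document}
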